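\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}

\title{The minimax regret of learning quantum states \\ under logarithmic loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the minimax regret of online learning of $d$-dimensional quantum states under logarithmic loss, which is the matrix version of Cover's universal portfolio problem. Our bounds are uniform in $d$ and in the horizon $T$. The regret is asymptotic to $2T\log(1+\sqrt{d/T})$ when $T=o(d^3)$, and it equals $\frac{d^2-1}{2}\log(T/d^3)+O(d^2)$ when $T\geq d^3$. In particular, it has a square-root phase between $T=d$ and $T=d^3$ with no counterpart for portfolios, and in this phase a closed-form strategy is optimal. We prove corresponding results for comparators of every rank, and derive likelihood-ratio confidence sequences for state tomography.
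\end{abstract}

\section{Introduction}

Fix $d\geq 2$ and let $\calD$ be the set of $d\times d$ density matrices, that is, complex positive semidefinite matrices of unit trace. In each round $t=1,\dots,T$ a learner announces some $\rho_t\in\calD$, an adversary reveals a nonzero matrix $A_t\succeq 0$, and the learner loses $-\log\tr(A_t\rho_t)$. The regret against a fixed state $\sigma$ is
\begin{equation}
    \Reg_T(\sigma):=\sum_{t\leq T}\log\frac{\tr(A_t\sigma)}{\tr(A_t\rho_t)}.
\end{equation}
Writing $\calD_r$ for the states of rank at most $r$, we study the minimax regret
\begin{equation}
    R_T(d,r):=\inf_{\text{strategies}}\ \sup_{A_1,\dots,A_T}\ \max_{\sigma\in\calD_r}\ \Reg_T(\sigma),
\end{equation}
and above all the unrestricted case $R_T(d):=R_T(d,d)$. When $A_t$ is the observed effect of a quantum measurement, the loss is a negative log-likelihood. The game is thus the online form of maximum-likelihood state tomography~\cite{lin2020,zimmert2022}.

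If all matrices are diagonal, this is Cover's portfolio problem~\cite{cover1991}. Its value has been known since the work of Ordentlich and Cover~\cite{ordentlich1998}. It is asymptotic to $T\log(d/T)$ for $T=o(d)$, and equals $\frac{d-1}{2}\log(T/d)+O(d)$ for $T\geq d$~\cite{szpankowski2012}.

For general matrices, even the order of the value has been unknown. The best upper bounds are $O(\sqrt{dT\log d})$~\cite{lin2020} and $O(d^2\log T)$~\cite{hazan2007,tseng2025}. Li and Tseng~\cite{li2026} recently showed that no strategy has regret $O(d^p\log T)$ for any $p<2$, and they left the minimax rate open. This article determines it. Earlier bounds are collected in Section~\ref{sec:sota}, and further related work is in Appendix~\ref{sec:related}.

\paragraph{Main results.}
The answer involves two quantities,
\begin{equation}
    b_T:=2T\log\bigg(1+\sqrt{\frac dT}\bigg)\qquad\text{and}\qquad k:=2dr-r^2-1 .
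\end{equation}
The first is $T$ times the logarithm of the right edge of the Marchenko--Pastur law. The second is the number of real parameters of a state of rank $r$. Theorem~\ref{thm:main} shows that
\begin{align}
    R_T(d,r)&=(1+o(1))\,b_T &&\text{if } T=o(dr^2), \label{eq:short}\\
    R_T(d,r)&=\frac k2\log\frac{T}{dr^2}+O(dr) &&\text{if } T\geq dr^2, \label{eq:long}
\end{align}
where the implied constant is absolute. It also gives the order of $R_T(d,r)$ for every triple $(T,d,r)$. For $r=d$ this reads
\begin{equation}
\label{eq:three}
    R_T(d)\asymp
    \begin{cases}
        T\log(1+d/T), & T\leq d,\\
        \sqrt{dT}, & d\leq T\leq d^3,\\
        d^2\log(2T/d^3), & T\geq d^3.
    \end{cases}
\end{equation}

Portfolio regret becomes logarithmic as soon as $T$ exceeds the number of parameters. A state has about $d^2$ parameters, yet its regret becomes logarithmic only after $d^3$ rounds. For $d\ll T\ll d^3$ it is $(2+o(1))\sqrt{dT}$. Since $d$ is exponential in the number of qubits, this phase is long: with ten qubits it lasts for about $10^9$ rounds.

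The upper bounds rest on the barrier method of Batson, Spielman and Srivastava~\cite{bss2012}. That method uses a test matrix to decide which vector to add to a sparsifier. We play the test matrix as a prediction, which gives regret $b_T$ with no assumption on the gradients of the loss. For long horizons we build a local version of this strategy, whose regret is $O(\theta\sqrt{dT}+d)$ against states within Hellinger distance $\theta$ of a given guess. We then mix over a net of guesses. The main lower bounds come from an adversary who plays random Gaussian rank-one matrices.

\paragraph{Contributions.}
\begin{enumerate}
    \item We give a closed-form strategy with regret at most $b_T\leq 2\sqrt{dT}$ that uses $O(d^3)$ arithmetic operations per round. Its leading constant is optimal whenever $T=o(d^3)$.
    \item We determine $R_T(d,r)$ up to a constant factor for all $T$, $d$ and $r$, and to first order outside the window $T\asymp dr^2$.
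    \item We extend the upper bounds to unknown horizon and rank. This yields confidence sequences for adaptive tomography with a closed-form threshold.
\end{enumerate}

\paragraph{Outline.}
Section~\ref{sec:barrier} presents the closed-form strategy. Section~\ref{sec:mixture} localizes it and proves the upper bound for long horizons. Section~\ref{sec:lower} gives the lower bounds and the main theorem. Section~\ref{sec:cs} treats unknown horizons and confidence sequences.

\subsection{State-of-the-art regret bounds}
\label{sec:sota}

Table~\ref{tab:bounds} lists the known results for $r=d$. The upper bounds fall into two families. First-order methods~\cite{lin2020,tsai2023} have regret $\sqrt{dT}$ up to logarithmic factors. Methods that exploit the curvature of the loss~\cite{hazan2007,zimmert2022,tseng2025} have regret polylogarithmic in $T$, at a higher cost per round. By~\eqref{eq:three}, no method improves on the square-root rate before time $d^3$, and the logarithmic factors of the first family can be removed.

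\begin{table}[h!]
    \centering
    \small
    \renewcommand{\arraystretch}{1.25}
    \begin{tabular}{l|c|l}
    \emph{Result} & \emph{Type} & \emph{Regret} \\ \hline
    Q-Soft-Bayes~\cite{lin2020} & upper & $O(\sqrt{dT\log d})$ \\
    Log-determinant mirror descent~\cite{tsai2023} & upper & $O(\sqrt{dT\log T})$ \\
    Schr\"odinger's BISONS~\cite{zimmert2022} & upper & $O(d^3\log^2T)$ \\
    Exponential weights~\cite{hazan2007}, VB-FTRL~\cite{tseng2025} & upper & $O(d^2\log T)$ \\
    Li and Tseng~\cite{li2026} & lower & not $O(d^p\log T)$ for $p<2$ \\ \hline
    Theorem~\ref{thm:main}, $T=o(d^3)$ & both & $(1+o(1))\,2T\log(1+\sqrt{d/T})$ \\
    Theorem~\ref{thm:main}, $T\geq d^3$ & both & $\frac{d^2-1}{2}\log(T/d^3)+O(d^2)$
    \end{tabular}
    \caption{Bounds on the regret against all $d$-dimensional states. The earlier upper bounds are written for $T\geq d$.}
    \label{tab:bounds}
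\end{table}

\subsection{Notation and conventions}

Throughout, $d\geq 2$, $1\leq r\leq d$, and logarithms are natural unless a base is shown. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The constants $c,C,C_0,C_1$, and those hidden in $O(\cdot)$ and $\asymp$, are absolute.

A strategy is a sequence of Borel maps $(A_1,\dots,A_{t-1})\mapsto\rho_t$. The loss is convex, so randomization does not help the learner. The \emph{wealth} of a strategy and that of a fixed state are
\begin{equation}
    K_t:=\prod_{s\leq t}\tr(A_s\rho_s),\qquad K_t(\sigma):=\prod_{s\leq t}\tr(A_s\sigma).
\end{equation}
Thus $\Reg_t(\sigma)=\log(K_t(\sigma)/K_t)$, which we read as $+\infty$ if $K_t=0$. A round with $A_t=I$ changes neither wealth. Hence a worst-case regret bound at time $T$ also holds at all earlier times, and $R_T(d,r)$ is nondecreasing in $T$ as well as in $r$.

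A standard complex Gaussian vector $g\in\C^d$ is normalized so that $\E[gg^*]=I$. We write $\mathrm{Gamma}(x)$ for the gamma law with shape $x$ and unit scale.

\section{A barrier strategy}
\label{sec:barrier}

It is convenient to choose an unnormalized matrix $P_t\succ0$ and to play $\rho_t=P_t/\tr P_t$. With $G_t:=A_t/\tr(A_tP_t)$, the regret splits as
\begin{equation}
\label{eq:split}
    \Reg_T(\sigma)=\sum_{t\leq T}\log\tr(G_t\sigma)+\sum_{t\leq T}\log\tr P_t .
\end{equation}
The learner therefore does well if $\tr P_t$ stays close to $1$ while the top eigenvalue of $\sum_tG_t$ stays close to $T$. The difficulty is that $G_t$ can be very large in directions where $P_t$ is small.

The following lemma deals with this. It is a weighted form of the upper barrier step of Batson, Spielman and Srivastava~\cite{bss2012}, which de Carli Silva, Harvey and Sato~\cite{silva2016} extended from rank one to arbitrary rank.

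\begin{lemma}[Barrier step]
\label{lem:step}
Let $X\succ0$ and $B\succ0$, and let $A\succeq0$ be nonzero. Set $P=XBX+X$ and $G=A/\tr(AP)$. Then $X^{-1}-G\succ0$ and
\begin{equation}
    \tr\big[B(X^{-1}-G)^{-1}\big]\leq\tr(BX)+1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $s=\tr(GX)$. Since $\tr(GP)=1$, we have $1-s=\tr(GXBX)>0$. The eigenvalues of $Q=X^{1/2}GX^{1/2}$ lie in $[0,s]$, so $I-Q\succ0$ and $(I-Q)^{-1}\preceq I+Q/(1-s)$. Therefore
\[
    (X^{-1}-G)^{-1}=X^{1/2}(I-Q)^{-1}X^{1/2}\preceq X+\frac{XGX}{1-s}.
\]
Taking the trace against $B$ gives the claim.
\end{proof}

Lemma~\ref{lem:step} holds for every $A$, so the learner can commit to $P$ before seeing $A$. The \emph{barrier strategy} for horizon $T$ starts from $Y_0=\sqrt{dT}\,I$. In round $t$ it sets
\begin{equation}
\label{eq:barrier}
    X_t=(Y_{t-1}+I)^{-1},\qquad \kappa_t=\tr Y_{t-1}^{-1}-\tr X_t,\qquad P_t=\frac{X_t^2}{\kappa_t}+X_t,
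\end{equation}
plays $\rho_t=P_t/\tr P_t$, and updates $Y_t=Y_{t-1}+I-G_t$.

\begin{theorem}
\label{thm:barrier}
The barrier strategy is well defined in every round. For all $A_1,\dots,A_T$ and all $\sigma\in\calD$, it satisfies
\begin{equation}
    \Reg_T(\sigma)\leq b_T=2T\log\bigg(1+\sqrt{\frac dT}\bigg)\leq2\sqrt{dT}.
\end{equation}
\end{theorem}

See Appendix~\ref{proof:barrier} for the proof. Each of the two sums in~\eqref{eq:split} contributes half of the bound. A round costs two matrix inversions and one matrix product.

\begin{remark}
If every $A_t$ is diagonal, then so is every matrix in~\eqref{eq:barrier}. We then obtain a portfolio with regret at most $2\sqrt{dT}$ that takes $O(d)$ operations per round.
\end{remark}

\section{Long horizons via the method of mixtures}
\label{sec:mixture}

For $T\gg dr^2$ the bound $b_T$ is too large. The usual remedy is to mix over constant predictions. We mix over strategies instead, each of which starts from a guess and goes on learning. The guesses then need only be accurate to within $r\sqrt{d/T}$, and this produces the ratio $T/(dr^2)$ in~\eqref{eq:long}.

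\subsection{A local strategy}

Let $W\succ0$ be a guess for the square root $\sigma^{1/2}$ of the comparator, and let $u>0$. Put
\begin{equation}
    B:=u^2W^2,\qquad H:=I+u^{-1}W^{-2},
\end{equation}
and for $Z\succeq0$ define
\begin{equation}
\label{eq:phi}
    \Phi(Z):=\min_{\nu\,:\,\nu H\succ Z}\Big\{\nu+\tr\big[B(\nu H-Z)^{-1}\big]\Big\}.
\end{equation}
The objective is strictly convex on an open half-line and tends to infinity at both ends, so it has a unique minimizer. Let $Z_t=\sum_{s\leq t}G_s$, and let $\nu_t$ be the minimizer for $Z=Z_{t-1}$. The \emph{local strategy} with parameters $(W,u)$ plays $\rho_t=P_t/\tr P_t$, where
\begin{equation}
    X_t=(\nu_tH-Z_{t-1})^{-1},\qquad P_t=X_tBX_t+X_t .
\end{equation}

The weight $B$ pulls the prediction towards $W^2$. However, it leaves $X_t$ poorly controlled in directions where $W$ is small, and $\tr X_t$ is part of $\tr P_t$. The term $u^{-1}W^{-2}$ in $H$ penalizes those directions. It makes $\tr P_t\leq1+d/(4u)$ whatever the spectrum of $W$.

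\begin{proposition}
\label{prop:local}
Let $\sigma\in\calD$ and $S=\sigma^{1/2}$. For all $A_1,\dots,A_T$, the local strategy satisfies
\begin{equation}
\label{eq:local}
    \Reg_T(\sigma)\leq u\|W-S\|_F^2+\Big(\frac Tu+2\|W\|_F\Big)\|W^{-1}S\|_F^2+\frac{dT}{4u}.
\end{equation}
\end{proposition}

The proof is given in Appendix~\ref{proof:local}. Suppose that $S$ is known up to error $\theta\leq1$ in Frobenius norm. Adding $\theta d^{-1/2}I$ to the guess makes $\|W^{-1}S\|_F^2=O(d)$, and the best choice of $u$ then gives regret $O(\theta\sqrt{dT}+d)$. The linear dependence on $\theta$ is what yields the constant $k/2$ below.

\subsection{Mixing over a net}

We recall the standard way to combine strategies, as in Cover's portfolio~\cite{cover1991}.

\begin{lemma}
\label{lem:mix}
Take countably many strategies with predictions $\rho^j_t\succ0$ and wealths $K_t^j$, and weights $\pi_j>0$ with $\sum_j\pi_j\leq1$. Then some strategy with positive definite predictions has $K_t\geq\pi_jK_t^j$ for all $j$ and $t$.
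\end{lemma}
\begin{proof}
Play $\rho_t=\sum_j\pi_jK^j_{t-1}\rho^j_t\big/\sum_j\pi_jK^j_{t-1}$. The wealth telescopes to $K_t=\sum_j\pi_jK_t^j/\sum_j\pi_j$.
\end{proof}

We also need a net whose size has the exact exponent $k$. Let $\calS_r:=\{\sigma^{1/2}:\sigma\in\calD_r\}$. Its elements are the positive semidefinite matrices of rank at most $r$ and unit Frobenius norm.

\begin{lemma}
\label{lem:net}
For each $\theta\in(0,1]$ there is a set $\calN\subseteq\calS_r$ with $|\calN|\leq e^{10dr}\theta^{-k}$ such that every element of $\calS_r$ is within Frobenius distance $\theta$ of $\calN$.
\end{lemma}

Running one local strategy for each point of the net gives the following bound.

\begin{theorem}
\label{thm:mixture}
For every $T\geq dr^2$ there is a strategy such that, for all $A_1,\dots,A_T$ and all $\sigma\in\calD_r$,
\begin{equation}
    \Reg_T(\sigma)\leq\frac k2\log\frac{T}{dr^2}+60\,dr .
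\end{equation}
\end{theorem}

Lemma~\ref{lem:net} and Theorem~\ref{thm:mixture} are proved in Appendices~\ref{proof:net} and~\ref{proof:mixture}. The net is exponentially large, so this strategy is not computationally efficient.

\section{Matching lower bounds}
\label{sec:lower}

Let $g_1,\dots,g_T$ be independent standard complex Gaussian vectors in $\C^d$, and let $A_t=g_tg_t^*$. Since $\E A_t=I$, every strategy has $\E K_T=1$, and hence $\E\log K_T\leq0$.

In hindsight one can do better. The top eigenvalues of $T^{-1}\sum_tA_t$ are close to $(1+\sqrt{d/T})^2$. Let $\sigma$ be the uniform mixture of the top $q$ eigenvectors. If $q$ is small compared to $d$ and $T$, then the numbers $\tr(A_t\sigma)$ average to about this value. If $q$ is also large, then they are nearly equal, and little is lost by taking logarithms. The next result makes this precise.

\begin{proposition}
\label{prop:edge}
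Let $q\leq r$ and $\ell$ be positive integers such that $\eta:=1/\ell+2q\ell/\min\{d,T\}\leq1$. Then
\begin{equation}
    R_T(d,r)\geq\E\max_{\sigma\in\calD_r}\log K_T(\sigma)\geq(1-\eta)\,b_T-\frac Tq .
\end{equation}
\end{proposition}

For long horizons we regard $K_T(\sigma)$ as a probability density with respect to the Gaussian law. Under this density $\sigma$ can be estimated to accuracy $O(\sqrt{d/T})$ in operator norm. Counting the states that can be told apart at this accuracy gives the second lower bound.

\begin{proposition}
\label{prop:packing}
There is an absolute constant $C$ such that, for all $T\geq d$,
\begin{equation}
    R_T(d,r)\geq\frac k2\log\frac T{dr^2}-C\,dr .
\end{equation}
\end{proposition}

The two propositions are proved in Appendices~\ref{proof:edge} and~\ref{proof:packing}. In Appendix~\ref{proof:main} we combine them with the upper bounds to obtain the main result.

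\begin{theorem}
\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold for all $d\geq2$, $1\leq r\leq d$ and $T\geq1$.
\begin{enumerate}
    \item[(i)] If $T\leq dr^2$, then $c\,b_T\leq R_T(d,r)\leq b_T$. Moreover, $R_T(d,r)/b_T\to1$ along every sequence of triples $(T,d,r)$ with $T/(dr^2)\to0$.
    \item[(ii)] If $T\geq dr^2$, then $R_T(d,r)\geq c\,dr$ and
    \begin{equation}
        \bigg|R_T(d,r)-\frac{2dr-r^2-1}{2}\log\frac T{dr^2}\bigg|\leq C\,dr .
    \end{equation}
\end{enumerate}
\end{theorem}

Since $dr/2\leq k\leq2dr$, part (ii) gives $R_T(d,r)\asymp dr\log(2T/(dr^2))$. Together with part (i), this proves~\eqref{eq:three}. Part (i) also shows that a rank constraint has no first-order effect while $T\ll dr^2$.

\section{Extension to unknown horizons and confidence sequences}
\label{sec:cs}

The strategies above are tuned to $T$ and $r$. One more mixture removes the tuning. Define $\beta_t(r):=b_t+\log(2t(t+1))$ for $t<dr^2$, and for $t\geq dr^2$ define
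\begin{equation}
    \beta_t(r):=\min\Big\{b_t+\log(2t(t+1)),\ \frac k2\log\frac t{dr^2}+2\log\log_2\frac{4t}{dr^2}+62\,dr\Big\}.
\end{equation}

\begin{proposition}
\label{prop:anytime}
There is one strategy, depending only on $d$, for which $\Reg_t(\sigma)\leq\beta_t(r)$ for all $t\geq1$, all $r$, all $\sigma\in\calD_r$ and all sequences $(A_s)$.
\end{proposition}

The proof is in Appendix~\ref{proof:anytime}. Portfolio regret bounds can be turned into confidence sequences, as shown by Orabona and Jun~\cite{orabona2024} for scalar means and by Li and Tseng~\cite{li2026} for matrix parameters. We apply this principle to tomography.

An experimenter measures fresh copies of an unknown state $\rho_\star$, one at a time. The measurement at time $t$ may depend on the past. It is described by matrices $A_t(y)\succeq0$ and a measure $\mu_t$ with $\int A_t(y)\,\mu_t(\mathrm dy)=I$. Its outcome $y_t$ has $\mu_t$-density $\tr(A_t(y)\rho_\star)$. Put $A_t=A_t(y_t)$. Then $K_t(\rho)$ is the likelihood of $\rho$, and the log-likelihood ratio statistic is
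\begin{equation}
    \Lambda_t(\rho):=\max_{\sigma\in\calD_r}\log\frac{K_t(\sigma)}{K_t(\rho)} .
\end{equation}

\begin{theorem}
\label{thm:cs}
Let $\alpha\in(0,1)$ and $\rho_\star\in\calD_r$. For any adaptive choice of measurements, with probability at least $1-\alpha$ the state $\rho_\star$ belongs to all of the sets
\begin{equation}
    \big\{\rho\in\calD_r:\Lambda_t(\rho)<\beta_t(r)+\log(1/\alpha)\big\},\qquad t\geq1.
\end{equation}
Moreover, suppose that $r=d$, that $\rho_\star=I/d$, and that every measurement is the uniform one, $A(y)=d\,yy^*$ with $y$ on the unit sphere. If $d\leq t=o(d^3)$, then $\Lambda_t(\rho_\star)/\beta_t(d)\to1$ in probability.
\end{theorem}

See Appendix~\ref{proof:cs} for the proof. For $d\ll t\ll d^3$ the threshold is about $2\sqrt{dt}$, and the second statement shows that its leading constant cannot be lowered. In this range it is much smaller than the value $(d^2-1)/2$ suggested by Wilks' theorem.

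\section{Summary}

The minimax regret of learning quantum states under logarithmic loss is governed by the Marchenko--Pastur edge until time $d^3$, and by the number of parameters afterwards. Against states of rank $r$ the change occurs at time $dr^2$. Both upper bounds come from using a barrier step as a prediction rule.

Two questions remain. In the window $T\asymp dr^2$ we have found the regret only up to a constant factor. Also, the strategy of Theorem~\ref{thm:mixture} takes exponential time, and we do not know whether a polynomial-time strategy attains~\eqref{eq:long}.

\newpage
\appendix

\section{Related Work and Applications}
\label{sec:related}

The potential $\tr Y^{-1}$ and the matrix $P_t$ in~\eqref{eq:barrier} are due to Batson, Spielman and Srivastava~\cite{bss2012}. Weighted potentials appear in the proof of restricted invertibility by Spielman and Srivastava~\cite{spielman2012}. Chafa\"i and Tikhomirov~\cite{chafai2018} used the barrier method to reach the Marchenko--Pastur edge for sample covariance matrices. Allen-Zhu, Liao and Orecchia~\cite{allenzhu2015} interpreted the method as regret minimization for linear losses with the regularizer $-2\tr\rho^{1/2}$. The scalar form of this regularizer removes a factor $\sqrt{\log d}$ from the regret of multi-armed bandits~\cite{audibert2009}. What we add is the use of $P_t$ as the prediction under logarithmic loss, and the penalty $H$ that makes the local strategy work near singular states.

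Combining a net with a local bound in each cell is a familiar device in sequential prediction~\cite{cesa2001,gaillard2015}. The proof of Lemma~\ref{lem:net} contains a weak form of Szarek's entropy bound for Grassmannians~\cite{szarek1998}. The counting argument in Proposition~\ref{prop:packing} follows Rissanen~\cite{rissanen1984}. The estimator used there is a Gaussian form of the linear estimator for the uniform measurement, which was analyzed in operator norm by Gu\c{t}\u{a}, Kahn, Kueng and Tropp~\cite{guta2020}.

The times $dr^2$ and $d^3$ also arise in tomography with single-copy measurements. At constant accuracy in trace norm, $\Theta(dr^2)$ copies are necessary and sufficient for nonadaptive measurements~\cite{haah2017,guta2020}. For general states, $\Omega(d^3)$ copies are needed even with adaptivity~\cite{chen2023}.

Likelihood-ratio regions for quantum states were proposed by Blume-Kohout~\cite{blume2012}. Scholten and Blume-Kohout~\cite{scholten2018} studied how the positivity constraint causes Wilks' theorem to fail. Theorem~\ref{thm:cs} gives a threshold that is valid at all sample sizes and for all adaptive single-copy designs.

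Finally, Theorem~\ref{thm:barrier} gives a stochastic method for maximum-likelihood tomography, the application considered in~\cite{lin2020}. Draw the $A_t$ independently and uniformly from a data set, and output the average prediction. By convexity, its mean negative log-likelihood exceeds the minimum by at most $2\sqrt{d/T}$ in expectation.

\section{Omitted Proofs}

\subsection{Proof of Theorem~\ref{thm:barrier}}
\label{proof:barrier}

We show by induction that $Y_t\succ0$ and $\tr Y_t^{-1}\leq\sqrt{d/T}$. This holds for $t=0$. Suppose that it holds for $t-1$. The matrices $X_t$ and $Y_{t-1}^{-1}$ commute, and $Y_{t-1}^{-1}-X_t=Y_{t-1}^{-1}X_t\succeq X_t^2$. Hence $\kappa_t\geq\tr X_t^2>0$, and
\begin{equation}
\label{eq:trace-bound}
    \tr P_t\leq1+\tr X_t\leq1+\sqrt{d/T}.
\end{equation}
Apply Lemma~\ref{lem:step} with $X=X_t$ and $B=I/\kappa_t$. It gives $Y_t=X_t^{-1}-G_t\succ0$ and
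\[
    \tr Y_t^{-1}\leq\tr X_t+\kappa_t=\tr Y_{t-1}^{-1},
\]
which completes the induction.

Now $\sum_{t\leq T}G_t=Y_0+TI-Y_T\preceq(T+\sqrt{dT})I$. By concavity of the logarithm,
\[
    \sum_{t\leq T}\log\tr(G_t\sigma)\leq T\log\Big(\frac1T\sum_{t\leq T}\tr(G_t\sigma)\Big)\leq T\log\big(1+\sqrt{d/T}\big).
\]
Substituting this and~\eqref{eq:trace-bound} into~\eqref{eq:split} proves the theorem. \qed

\subsection{Proof of Proposition~\ref{prop:local}}
\label{proof:local}

\emph{The trace of $P_t$.} The first-order condition for $\nu_t$ in~\eqref{eq:phi} is
\[
    1=\tr(HX_tBX_t)=\tr(X_tBX_t)+u\tr(W^{-2}X_tW^2X_t).
\]
Work in an eigenbasis of $W$, with eigenvalues $w_i$, and let $x_{ij}$ be the entries of $X_t$. Since $|x_{ij}|=|x_{ji}|$,
\[
    \tr(W^{-2}X_tW^2X_t)=\sum_{i,j}\frac12\bigg(\frac{w_j^2}{w_i^2}+\frac{w_i^2}{w_j^2}\bigg)|x_{ij}|^2\geq\tr X_t^2 .
\]
As $x-ux^2\leq1/(4u)$ for all real $x$, it follows that
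\begin{equation}
\label{eq:local-trace}
    \tr P_t=\tr(X_tBX_t)+\tr X_t\leq1+\tr(X_t-uX_t^2)\leq1+\frac d{4u}.
\end{equation}

\emph{The growth of $\Phi$.} By Lemma~\ref{lem:step}, $\nu_tH-Z_t=X_t^{-1}-G_t\succ0$, so $\nu_t$ is feasible for $Z_t$. The same lemma gives
\[
    \Phi(Z_t)\leq\nu_t+\tr\big[B(X_t^{-1}-G_t)^{-1}\big]\leq\nu_t+\tr(BX_t)+1=\Phi(Z_{t-1})+1 .
\]
Also $\Phi(0)=2\sqrt{\tr(BH^{-1})}\leq2u\|W\|_F$, because $H\succeq I$. Therefore $\Phi(Z_T)\leq T+2u\|W\|_F$.

\emph{The comparator.} Let $\nu$ be the minimizer for $Z_T$ and put $Y=\nu H-Z_T\succ0$, so that $\nu=\Phi(Z_T)-\tr(BY^{-1})$. We have $\tr(H\sigma)=1+h$, where $h:=\|W^{-1}S\|_F^2/u\geq0$. Hence
\[
    \tr(Z_T\sigma)=(1+h)\nu-\tr(Y\sigma)\leq(1+h)\Phi(Z_T)-\tr(BY^{-1})-\tr(Y\sigma).
\]
The last two terms satisfy
\[
    \tr(BY^{-1})+\tr(Y\sigma)=\|uY^{-1/2}W\|_F^2+\|Y^{1/2}S\|_F^2\geq2u\tr(WS).
\]
Since $\|S\|_F=1$, we also have $2\|W\|_F-2\tr(WS)\leq\|W\|_F^2+1-2\tr(WS)=\|W-S\|_F^2$. Combining these bounds,
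\begin{equation}
\label{eq:local-linear}
    \tr(Z_T\sigma)-T\leq u\|W-S\|_F^2+h\,(T+2u\|W\|_F).
\end{equation}
Finally, apply $\log x\leq x-1$ to each term of~\eqref{eq:split}, and use~\eqref{eq:local-trace} and~\eqref{eq:local-linear}. This gives~\eqref{eq:local}. \qed

\subsection{Proof of Lemma~\ref{lem:net}}
\label{proof:net}

Call a set $\delta$-separated if its points are more than $\delta$ apart. We use two standard volume bounds for a ball of radius $a$ in a real normed space of dimension $n$. Every $\delta$-separated subset of the ball has at most $(1+2a/\delta)^n$ points, and every maximal one has at least $(a/\delta)^n$ points. Put $\delta=\theta/5$.

We first cover the possible ranges. Let $\Pi_1,\dots,\Pi_N$ be a maximal $\delta$-separated set of rank-$r$ orthogonal projections in operator norm. Write $\Pi_j=V_jV_j^*$ with isometries $V_j\in\C^{d\times r}$. Let $\calM$ be a maximal $(\delta/2)$-separated subset of $\{M\in\C^{r\times r}:\|M-I\|\leq1/2\}$, so that $|\calM|\geq\delta^{-2r^2}$.

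The matrices $V_jM$ with $j\leq N$ and $M\in\calM$ have norm at most $3/2$, and they are $(\delta/2)$-separated. This is clear for a fixed $j$. For $i\neq j$,
\[
    \|V_jM-V_iM'\|\geq\|(I-\Pi_i)V_jM\|\geq\tfrac12\|(I-\Pi_i)\Pi_j\|=\tfrac12\|\Pi_i-\Pi_j\|>\delta/2,
\]
where the equality holds because the two projections have the same rank. Hence $N\delta^{-2r^2}\leq(7/\delta)^{2dr}$, that is, $N\leq7^{2dr}\delta^{-2r(d-r)}$.

Next, for each $j$ let $\calN_j$ be a maximal $\delta$-separated subset, in Frobenius norm, of $\{S\in\calS_r:S=\Pi_jS\Pi_j\}$. This set lies on the unit sphere of a Euclidean space of dimension $n=r^2$. The balls of radius $\delta/2$ around the points of $\calN_j$ are disjoint and lie in the shell with radii $1\pm\delta/2$. Therefore
\[
    |\calN_j|\leq\frac{(1+\delta/2)^n-(1-\delta/2)^n}{(\delta/2)^n}\leq2n\,(3/\delta)^{n-1}.
\]
Let $\calN=\bigcup_j\calN_j$. Since $2r(d-r)+r^2-1=k\leq2dr$ and $\log(2r^2)\leq dr$,
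\[
    \log|\calN|\leq2dr\log7+\log(2r^2)+r^2\log3+k\log(5/\theta)\leq10dr+k\log(1/\theta).
\]

It remains to check that $\calN$ is a net. Given $S\in\calS_r$, choose a rank-$r$ projection $\Pi$ with $S=\Pi S\Pi$, and choose $j$ with $\|\Pi-\Pi_j\|\leq\delta$. Then $\|S-\Pi_jS\Pi_j\|_F\leq2\delta<1$. Rescaling $\Pi_jS\Pi_j$ to unit Frobenius norm moves it by at most $2\delta$, and the result is within $\delta$ of $\calN_j$. The total distance is at most $5\delta=\theta$. \qed

\subsection{Proof of Theorem~\ref{thm:mixture}}
\label{proof:mixture}

Let $\theta=r\sqrt{d/T}\leq1$ and $u=T/r$, and take $\calN$ from Lemma~\ref{lem:net}. For each $S'\in\calN$, run the local strategy with $W=S'+\theta d^{-1/2}I$. Combine these strategies by Lemma~\ref{lem:mix} with equal weights.

Fix $\sigma\in\calD_r$, let $S=\sigma^{1/2}$, and choose $S'\in\calN$ with $\|S-S'\|_F\leq\theta$. The corresponding $W$ satisfies $\|W-S\|_F\leq2\theta$, $\|W\|_F\leq2$ and $\|W^{-1}\|\leq\sqrt d/\theta$. Thus
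\[
    \|W^{-1}S\|_F\leq\|I\|_F+\|W^{-1}\|\,\|S-W\|_F\leq3\sqrt d .
\]
By Proposition~\ref{prop:local}, this local strategy has regret at most
\[
    4u\theta^2+9d\Big(\frac Tu+4\Big)+\frac{dT}{4u}=4dr+9d(r+4)+\frac{dr}4\leq50\,dr
\]
against $\sigma$. Mixing adds at most $\log|\calN|\leq10dr+\frac k2\log(T/(dr^2))$. \qed

\subsection{Proof of Proposition~\ref{prop:edge}}
\label{proof:edge}

The first inequality holds because $\E\log K_T\leq0$ for every strategy. For the second, let $\psi$ be the digamma function. Recall that the logarithm of a $\mathrm{Gamma}(x)$ variable has mean $\psi(x)$, and that
\begin{equation}
\label{eq:digamma}
    \log x-1/x\leq\psi(x)\leq\log x .
\end{equation}
In particular, $\psi(x)\geq\log(x-1)$ for $x>1$. Write $m=\min\{d,T\}$, $M=\max\{d,T\}$ and $n=q\ell$. The assumption $\eta\leq1$ gives $n\leq m/2$.

\emph{Reduction to singular values.} Let $\Gamma=[g_1,\dots,g_T]\in\C^{d\times T}$. Its singular values $s_1>\dots>s_m$ are almost surely distinct. Let $u_j$ and $v_j$ be the left and right singular vectors, and put $\sigma=q^{-1}\sum_{j\leq q}u_ju_j^*\in\calD_r$. For a fixed $t$,
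\[
    g_t^*\sigma g_t=\frac1q\sum_{j\leq q}s_j^2w_j,\qquad w_j:=|\langle v_j,e_t\rangle|^2 .
\]
The law of $\Gamma$ is invariant under right multiplication by unitary matrices. So, given the singular values, $(w_1,\dots,w_q)$ is distributed as the first $q$ coordinates of a uniform point of the probability simplex in $\mathbb R^T$. With $w=\sum_{j\leq q}w_j$, this gives $\E\log w=\psi(q)-\psi(T)$ and $\E[w_j/w\mid s_1,\dots,s_m]=1/q$. By concavity,
\[
    \log\sum_{j\leq q}s_j^2w_j\geq\log w+\sum_{j\leq q}\frac{w_j}{w}\log s_j^2 .
\]
Taking expectations and using~\eqref{eq:digamma},
\begin{equation}
\label{eq:to-singular}
    \E\log(g_t^*\sigma g_t)\geq\frac2q\,\E\log(s_1\cdots s_q)-\log T-\frac1q .
\end{equation}

\emph{The top singular values.} We use the bidiagonal model of Dumitriu and Edelman~\cite{dumitriu2002} in the complex case. It states that $(s_1,\dots,s_m)$ has the same law as the singular values of an $m\times m$ lower bidiagonal matrix $L$ with independent nonnegative entries, where
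\[
    L_{jj}^2\sim\mathrm{Gamma}(M-j+1),\qquad L_{j+1,j}^2\sim\mathrm{Gamma}(m-j).
\]
Split $\{1,\dots,n\}$ into $q$ consecutive blocks of length $\ell$. Let $J\in\mathbb R^{m\times q}$ be the isometry whose columns are the normalized indicator vectors of the blocks. The matrix $J^*LJ$ is lower triangular. Its $i$-th diagonal entry $z_i$ is $1/\ell$ times the sum of the $\ell$ diagonal entries and the $\ell-1$ subdiagonal entries of $L$ inside block $i$. Compression does not increase singular values, so the product of the top $q$ singular values of $L$ is at least $\det(J^*LJ)=z_1\cdots z_q$.

For $j\leq n$ we have $\E\log L_{jj}\geq\frac12\log(M-n)$. For $j\leq n-1$ we have $\E\log L_{j+1,j}\geq\frac12\log(m-n)$. Jensen's inequality for the convex function $(y_j)\mapsto\log\sum_je^{y_j}$ now gives
\begin{align*}
    \exp(\E\log z_i)&\geq\sqrt{M-n}+\Big(1-\frac1\ell\Big)\sqrt{m-n}\\
    &\geq\sqrt M+\sqrt m-\frac n{\sqrt M}-\frac n{\sqrt m}-\frac{\sqrt m}\ell\\
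    &\geq\sqrt M+\sqrt m-\eta\sqrt m\ \geq\ \sqrt T+(1-\eta)\sqrt d .
\end{align*}
Substitute this into~\eqref{eq:to-singular} and sum over $t$. We obtain
\[
    \E\log K_T(\sigma)\geq2T\log\Big(1+(1-\eta)\sqrt{d/T}\Big)-\frac Tq\geq(1-\eta)b_T-\frac Tq,
\]
where the last step uses the concavity of $x\mapsto\log(1+x)$. \qed

\subsection{Proof of Proposition~\ref{prop:packing}}
\label{proof:packing}

\emph{An estimator.} For $\sigma\in\calD$, let $\mathbb P_\sigma$ be the law of $(g_1,\dots,g_T)$ that has density $K_T(\sigma)=\prod_tg_t^*\sigma g_t$ with respect to the standard Gaussian law. Under $\mathbb P_\sigma$ the vectors $g_t$ are i.i.d. Put $\widehat\sigma=T^{-1}\sum_tg_tg_t^*-I$.

Fix a unit vector $x$ and let $p=x^*\sigma x$. Under the Gaussian law, $\xi=|\langle x,g_t\rangle|^2$ is standard exponential and $\E[g_t^*\sigma g_t\mid\xi]=p\xi+1-p$. Under $\mathbb P_\sigma$ it therefore has density $(p\xi+1-p)e^{-\xi}$. Its mean is $1+p$, and the mean of $e^{\xi/2}$ is at most $4$. Bernstein's inequality for sub-exponential variables~\cite[Section~2.8]{vershynin2018} gives
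\[
    \mathbb P_\sigma\big(|x^*(\widehat\sigma-\sigma)x|>y\big)\leq2\exp\big(-cT\min\{y,y^2\}\big),\qquad y>0.
\]
The unit sphere of $\C^d$ has a $\frac14$-net with at most $9^{2d}$ points. The norm of a Hermitian matrix is at most twice the largest absolute value of its quadratic form on such a net. Since $T\geq d$, a union bound gives an absolute constant $C_1\geq1$ with
\begin{equation}
\label{eq:estimator}
    \mathbb P_\sigma\big(\|\widehat\sigma-\sigma\|\leq C_1\sqrt{d/T}\big)\geq1/2\qquad\text{for all }\sigma\in\calD.
\end{equation}

\emph{A packing.} Consider pairs $(E,F)$, where $E$ is a traceless Hermitian $r\times r$ matrix and $F\in\C^{(d-r)\times r}$. With the norm $\max\{\|E\|,\|F\|\}$, they form a real normed space of dimension $k$. To a pair of norm at most $1/2$ we associate $M=I+E$ and
\[
    \sigma=\frac ar\begin{pmatrix}M&F^*\\F&FM^{-1}F^*\end{pmatrix},\qquad a=\frac{r}{r+\tr(FM^{-1}F^*)} .
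\]
This is a state of rank $r$. The matrix $FM^{-1}F^*$ has rank at most $r$ and norm at most $1/2$, so $a\in[2/3,1]$.

Suppose that two such states satisfy $\|\sigma-\sigma'\|\leq\delta/r$. Since $a$ is the trace of the upper left block of $\sigma$, we have $|a-a'|\leq\delta$. Comparing blocks gives $\|aM-a'M'\|\leq\delta$ and $\|aF-a'F'\|\leq\delta$. Hence
\[
    \|E-E'\|\leq\frac{\delta+\delta\|M'\|}{a}\leq4\delta,\qquad\|F-F'\|\leq\frac{\delta+\delta\|F'\|}a\leq4\delta .
\]
A maximal $4\delta$-separated set of pairs in the ball of radius $1/2$ therefore yields $N\geq(8\delta)^{-k}$ states $\sigma_1,\dots,\sigma_N\in\calD_r$ that are more than $\delta/r$ apart.

\emph{Counting.} Take $\delta=2C_1r\sqrt{d/T}$. Then the events $\Omega_j=\{\|\widehat\sigma-\sigma_j\|\leq C_1\sqrt{d/T}\}$ are disjoint. If a strategy has worst-case regret $R$ against $\calD_r$, then $K_T(\sigma_j)\leq e^RK_T$ pointwise. Taking expectations under the Gaussian law and using~\eqref{eq:estimator},
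\[
    \frac N2\leq\sum_j\mathbb P_{\sigma_j}(\Omega_j)=\sum_j\E\big[K_T(\sigma_j)\mathbf 1_{\Omega_j}\big]\leq e^R\,\E K_T=e^R .
\]
Thus $R\geq\frac k2\log(T/(dr^2))-k\log(16C_1)-\log2$. The claim follows because $k\leq2dr$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
\label{proof:main}

The upper bounds are Theorems~\ref{thm:barrier} and~\ref{thm:mixture}. For the lower bounds we first record that
\begin{equation}
\label{eq:diagonal}
    R_T(d,1)\geq T\log(d/T).
\end{equation}
Indeed, let the adversary play $A_t=e_ie_i^*$, where $i$ indexes a smallest diagonal entry of $\rho_t$. Then $K_T\leq d^{-T}$. At most $T$ basis vectors are used, and their uniform superposition is a pure state with wealth at least $T^{-T}$.

\emph{The constant factor in (i).} Recall that $2dq-q^2-1\geq dq/2$ for $1\leq q\leq d$. By Proposition~\ref{prop:packing}, there is therefore an absolute constant $C_0\geq1$ such that
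\begin{equation}
\label{eq:dq}
    R_T(d,q)\geq dq\qquad\text{whenever }T\geq C_0dq^2 .
\end{equation}
Let $T\leq dr^2$. There are three cases.
\begin{itemize}
    \item If $T\leq d/2$, then $(1+\sqrt{d/T})^2\leq(d/T)^3$. So~\eqref{eq:diagonal} gives $R_T(d,r)\geq b_T/3$.
    \item If $d/2<T\leq C_0d$, then monotonicity in $T$ and~\eqref{eq:diagonal} give $R_T(d,r)\geq\lfloor d/2\rfloor\log2\geq d/5$. Meanwhile $b_T\leq2\sqrt{C_0}\,d$.
    \item If $T>C_0d$, let $q=\lfloor\sqrt{T/(C_0d)}\rfloor$, which lies in $[1,r]$. By~\eqref{eq:dq}, $R_T(d,r)\geq dq\geq\frac12\sqrt{dT/C_0}\geq b_T/(4\sqrt{C_0})$.
\end{itemize}

\emph{The limit in (i).} Let $\delta:=T/(dr^2)\to0$. By passing to subsequences, we may assume that either $T/d\to0$, or $T/d\geq a$ for a fixed $a\in(0,1]$. In the first case $b_T\sim T\log(d/T)$, and~\eqref{eq:diagonal} suffices.

In the second case $r\to\infty$, and so $r\delta^{1/3}=(rT/d)^{1/3}\to\infty$. Apply Proposition~\ref{prop:edge} with $q=\lceil r\delta^{1/3}\rceil$ and $\ell=\lceil\delta^{-1/6}\rceil$. Eventually $q\leq r$ and $q\ell\leq4r\delta^{1/6}$. Since $\min\{d,T\}\geq ar$, we get
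\[
    \eta\leq\Big(1+\frac8a\Big)\delta^{1/6},\qquad\frac Tq\leq\delta^{1/6}\sqrt{dT}.
\]
The inequality $\log(1+x)\geq x/(1+x)$ gives $b_T\geq2\sqrt{dT}/(1+a^{-1/2})$. Therefore
\begin{equation}
\label{eq:gaussian-sharp}
    R_T(d,r)\geq\E\max_{\sigma\in\calD_r}\log K_T(\sigma)\geq(1-o(1))\,b_T .
\end{equation}

\emph{Part (ii).} The two-sided estimate follows from Theorem~\ref{thm:mixture} and Proposition~\ref{prop:packing}. By monotonicity in $T$ and part (i),
\[
    R_T(d,r)\geq c\,b_{dr^2}=2c\,dr^2\log(1+1/r)\geq c\,dr .
\]
This completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:anytime}}
\label{proof:anytime}

All of our strategies remain well defined beyond their horizons. For each $n\geq1$, give weight $1/(2n(n+1))$ to the barrier strategy with horizon $n$. For each $j\geq1$ and $r\leq d$, give weight $1/(2j(j+1)r(r+1))$ to the strategy of Theorem~\ref{thm:mixture} with rank $r$ and horizon $2^jdr^2$. The weights sum to at most one, so Lemma~\ref{lem:mix} applies.

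The barrier strategy with $n=t$ gives $\Reg_t(\sigma)\leq b_t+\log(2t(t+1))$. If $t\geq dr^2$ and $\sigma\in\calD_r$, let $j$ be the least positive integer with $2^jdr^2\geq t$. Then $2^j\leq2t/(dr^2)$. The guarantee for horizon $2^jdr^2$ also holds at time $t$, so
\[
    \Reg_t(\sigma)\leq\frac k2\log\frac{2t}{dr^2}+60dr+\log(2r(r+1))+2\log(j+1).
\]
To finish, use $\frac k2\log2\leq dr$, $\log(2r(r+1))\leq dr$ and $j+1\leq\log_2(4t/(dr^2))$. \qed

\subsection{Proof of Theorem~\ref{thm:cs}}
\label{proof:cs}

For any strategy, $K_t/K_t(\rho_\star)$ is a nonnegative supermartingale with initial value one. Indeed, given the past, the ratio $\tr(A_t\rho_t)/\tr(A_t\rho_\star)$ has mean at most $\int\tr(A_t(y)\rho_t)\,\mu_t(\mathrm dy)=1$. By Ville's inequality~\cite{ville1939}, such a process ever reaches $1/\alpha$ with probability at most $\alpha$. For the strategy of Proposition~\ref{prop:anytime},
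\[
    \Lambda_t(\rho_\star)\leq\beta_t(r)+\log\frac{K_t}{K_t(\rho_\star)}\qquad\text{for all }t,
\]
and the first statement follows.

For the second statement, write $\Lambda=\Lambda_t(I/d)$. The outcomes are independent uniform unit vectors, and $\Lambda$ does not change when the $A_s$ are rescaled. We may therefore take $A_s=g_sg_s^*$ with standard Gaussian $g_s$. Then $\E\log K_t(I/d)\leq0$, and~\eqref{eq:gaussian-sharp} gives $\E\Lambda\geq(1-o(1))b_t$.

On the other hand, the supermartingale argument applied to the barrier strategy with horizon $t$ gives $\mathbb P(\Lambda\geq b_t+x)\leq e^{-x}$ for all $x>0$. Hence $\E(\Lambda-b_t)_+\leq1$, and
\[
    \E|\Lambda-b_t|=2\,\E(\Lambda-b_t)_+-\E(\Lambda-b_t)\leq2+o(b_t).
\]
The assumption $d\leq t=o(d^3)$ forces $d\to\infty$, and $b_t\geq\sqrt{dt}$. So $\Lambda/b_t\to1$ in probability, and $\beta_t(d)/b_t\to1$. \qed

\end{document}
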